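\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FP}{\mathrm{FP}}

\begin{document}

\begin{center}
{\bf \Large Almost finitely presented groups of\\ geometric dimension two}

\bigskip
{\bf MSC}: 57M20, 20F05, 20J05

{\bf Keywords}: aspherical 2-complex, type $\FP_2$, coherence, Eilenberg--Ganea problem
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract} There are groups of cohomological dimension 2 which are of type $\FP_2$ but are not finitely presented. Using the recent solution of Whitehead's asphericity problem, we prove that no such group has geometric dimension 2. In fact, if the fundamental group of an aspherical 2-complex is of type $\FP_2$ over $\Q$, then it is the fundamental group of a finite aspherical 2-complex.
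\end{quote}

\section{Introduction}

A basic question about 2-dimensional groups runs as follows. If the fundamental group of an aspherical 2-complex is almost finitely presented, must it be finitely presented? Without the restriction on dimension the answer is no, as Bestvina and Brady showed in 1997 (see \cite{BB}). Some of their examples even have cohomological dimension 2, and Leary later found uncountably many of this kind (see \cite{Le}).

A group of cohomological dimension 2 has geometric dimension 2 or 3 (see \cite{EG}). Bestvina and Brady proved that certain of their examples have geometric dimension 3, provided that Whitehead's asphericity conjecture is true. Two recent preprints show that this dimension gap does occur: \cite{OA} gives a finitely generated example, and \cite{Wh} proves Whitehead's conjecture. Examples of the gap do not decide our question, which asks whether it is forced by the failure of finite presentability. Positive answers were known in special classes, notably for subgroups of hyperbolic groups of cohomological dimension 2 (see \cite{Ge}) and for subgroups of one-relator groups (see \cite{JL}).

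By a 2-complex we mean a CW complex of dimension at most 2, which may be infinite. A group is locally indicable if each of its non-trivial finitely generated subgroups maps onto $\Z$.

\begin{definition}
A group $G$ is of type $\FP_2$ over a commutative ring $k$ if there is an exact sequence
$$P_2\to P_1\to P_0\to k\to 0$$
in which the $P_i$ are finitely generated projective $kG$-modules.
\end{definition}

Almost finitely presented means of type $\FP_2$ over $\Z$. This implies type $\FP_2$ over $\Q$, and the weaker condition turns out to be enough.

\begin{theorem}\label{main}
Let $G$ be the fundamental group of an aspherical 2-complex. Then the following are equivalent:

{\rm (i)} $G$ is of type $\FP_2$ over $\Q$;

{\rm (ii)} $G$ is finitely presented;

{\rm (iii)} $G$ is the fundamental group of a finite aspherical 2-complex.
\end{theorem}

A group is coherent if its finitely generated subgroups are finitely presented, and homologically coherent if they are almost finitely presented. Since covers of aspherical 2-complexes are aspherical 2-complexes, Theorem \ref{main} has the following consequences.

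\begin{corollary}
{\rm (a)} In the fundamental group of an aspherical 2-complex, every almost finitely presented subgroup is finitely presented. In particular such a group is coherent if and only if it is homologically coherent.

{\rm (b)} Every group of cohomological dimension 2 which is of type $\FP_2$ over $\Q$, but not finitely presented, has geometric dimension 3.
\end{corollary}

We quote two substantial results. The first is Corollary B of the preprint \cite{Wh}, on which Theorem \ref{main} therefore depends. The second is due to Jaikin-Zapirain and L\'opez-\'Alvarez (see \cite{JLA}, Corollary 1.4).

\bigskip
\noindent{\bf Asphericity Theorem:} Every connected subcomplex of a contractible 2-complex is aspherical and has locally indicable fundamental group.

\bigskip
\noindent{\bf Embedding Theorem:} The rational group algebra of a locally indicable group embeds in a division ring.

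\bigskip
The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are immediate. Given the Asphericity Theorem, (ii)$\Rightarrow$(iii) follows from a standard tower argument (see \cite{Ho} and \cite{HM}). Our contribution is (i)$\Rightarrow$(ii).

Let $Y$ be the aspherical 2-complex. Suppose that $Y$ had a finite subcomplex whose preimage in the universal cover was rationally acyclic. The remaining cells would then form a non-singular system of equations over a locally indicable group. Howie proved in \cite{Ho} that such a system cannot kill any element of that group, so the preimage would be simply connected. However, there is no reason for such a subcomplex to exist: each cell that we add in order to kill homology may bring new edges with it. In the next section we extend Howie's theorem so that it needs only an algebraic substitute for the subcomplex. In section 3 we show that type $\FP_2$ supplies this substitute. Theorems \ref{frei} and \ref{fp} do not use \cite{Wh}.

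\section{Adjoining relations without killing a subgroup}

Modules are left modules unless stated otherwise. For a group $\Pi$ we write $\otimes_\Pi$ for the tensor product over $\Q\Pi$, and $I_\Pi$ for the augmentation ideal of $\Q\Pi$. Thus $\Q\otimes_\Pi I_\Pi=H_1(\Pi;\Q)$.

Let $H$ be a subgroup of a group $\Lambda$. Put
$$M=\ker\big(\Q[\Lambda/H]\to\Q\big),\qquad \delta(g)=gH-H\in M\quad(g\in\Lambda).$$
Then $\delta(gh)=\delta(g)+g\delta(h)$. Hence for each subgroup $\Pi\le\Lambda$ there is a homomorphism
$$\delta_\Pi:\Pi\to\Q\otimes_\Pi M,\qquad g\mapsto 1\otimes\delta(g).$$

\begin{theorem}\label{frei}
Let $\pi:\Lambda\to L$ be a homomorphism to a locally indicable group and let $\mathcal A\subset\Lambda$. Suppose that:

{\rm (1)} there is an exact sequence $B\stackrel{\partial}\to C\to M\to 0$, with $B$ and $C$ projective $\Q\Lambda$-modules, such that $\Q L\otimes_\Lambda\partial$ is a split injection of $\Q L$-modules;

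{\rm (2)} the elements $\delta_\Lambda(a)$, for $a\in\mathcal A$, are linearly independent over $\Q$.

\noindent Then $\pi$ kills every element of $H$ that lies in the normal closure of $\mathcal A$.
\end{theorem}

If $\Lambda$ is the free product of $H$ with a free group and $\pi$ is a retraction onto $H$, then we may take $B=0$ and we recover Howie's theorem. Our proof is modelled on his, but his tower of finite complexes is replaced by a minimal subgroup with a suitable homological property.

We need three lemmas. The first is a form of the filtration argument of Adams and Strebel (see \cite{Ad} and \cite{St}).

\begin{lemma}\label{filt}
Let $f:P\to P'$ be a map of projective $\Q\Pi$-modules, and let $V=V_0\supset V_1\supset\cdots$ be right $\Q\Pi$-modules with zero intersection. If $(V_n/V_{n+1})\otimes_\Pi f$ is injective for all $n$, then $V\otimes_\Pi f$ is injective.
\end{lemma}

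\begin{proof}
The $V_n\otimes_\Pi P$ are subspaces of $V\otimes_\Pi P$ with zero intersection, since this is clear for free modules and passes to direct summands. So a non-zero $z\in V\otimes_\Pi P$ lies in $V_n\otimes_\Pi P$, but not in $V_{n+1}\otimes_\Pi P$, for some $n$. Its image in $(V_n/V_{n+1})\otimes_\Pi P'$ is non-zero. Hence so is its image in $V_n\otimes_\Pi P'\subset V\otimes_\Pi P'$.
\end{proof}

Our filtrations come from the augmentation ideal $J$ of the group algebra $\Q[U]$, where $U$ is an additive subgroup of a rational vector space. Here $\bigcap_n J^n=0$. Indeed, given a non-zero $z\in\Q[U]$, choose a linear functional $\lambda$ which is injective on its support. The ring homomorphism $\Q[U]\to\Q[[t]]$ defined by $u\mapsto\exp(\lambda(u)t)$ takes $J$ into $(t)$ and does not kill $z$.

From now on assume hypothesis (1), and let $\Lambda$ act on $\Q L$-modules through $\pi$.

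\begin{definition}
A subgroup $\Pi\le\Lambda$ is good if $V\otimes_\Pi\partial$ is injective for every right $\Q L$-module $V$.
\end{definition}

By (1), $\Lambda$ itself is good. If $\Pi$ is good, then $V\otimes_\Pi\partial$ is injective for every right $\Q[\pi(\Pi)]$-module $V$, because such a module is a direct summand of the restriction of $V\otimes_{\pi(\Pi)}\Q L$.

For subgroups $\Pi'\le\Pi$, a right $\Q\Pi$-module $V$ and a $\Q\Pi$-module $P$, we will use the natural isomorphism
\begin{equation}\label{shap}
V\otimes_{\Pi'}P\;\cong\;\big(V\otimes_\Q\Q[\Pi'\backslash\Pi]\big)\otimes_\Pi P,\tag{$*$}
\end{equation}
in which $\Pi$ acts diagonally on the bracket.

\begin{lemma}\label{good}
{\rm (a)} The intersection of a non-empty chain of good subgroups is good.

{\rm (b)} Let $\Pi$ be good and let $U$ be a $\Q[\pi(\Pi)]$-module. Let $d:\Pi\to U$ be a derivation, so that $d(gh)=d(g)+\pi(g)d(h)$. Then the subgroup $d^{-1}(0)$ is good.
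\end{lemma}

\begin{proof}
Let $V$ be a right $\Q L$-module.

(a) Let $\Pi$ be the intersection and let $z\in V\otimes_\Pi B$ be non-zero. Embed $B$ as a direct summand of a free $\Q\Lambda$-module. By \eqref{shap}, the coordinates of $z$ then lie in $V\otimes_\Q\Q[\Pi\backslash\Lambda]$, and together they involve only finitely many cosets. These cosets remain distinct modulo some member $\Pi'$ of the chain, so $z$ has non-zero image in $V\otimes_{\Pi'}B$. As $\Pi'$ is good, $z$ has non-zero image in $V\otimes_{\Pi'}C$, and hence in $V\otimes_\Pi C$.

(b) The group $\Pi$ acts on the set $U$ by $g\cdot u=\pi(g)u+d(g)$, and $\Pi'=d^{-1}(0)$ is the stabilizer of $0$. Use inverses to make this a right action. Then $\Q[\Pi'\backslash\Pi]$ is a direct summand of the permutation module $\Q[U]$. By \eqref{shap} it suffices to show that $(V\otimes_\Q\Q[U])\otimes_\Pi\partial$ is injective.

Each element of $\Pi$ acts on $\Q[U]$ by an augmentation preserving ring automorphism followed by multiplication by an element of the group $U$. So it preserves each power $J^n$ of the augmentation ideal. Elements of $\Pi\cap\ker\pi$ act by multiplication alone, and so act trivially on $J^n/J^{n+1}$. Thus the $V\otimes_\Q J^n$ form a filtration with zero intersection whose successive quotients are $\Q[\pi(\Pi)]$-modules. Now apply Lemma \ref{filt}.
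\end{proof}

The last lemma adapts the argument that finitely generated flat modules over a subring of a division ring are projective (see \cite{Jo}). Division rings are used for a similar purpose in \cite{JL}.

\begin{lemma}\label{flat}
Let $R$ be a subring of a division ring $D$, and let
$$0\to K\to N\to F\to 0$$
be an exact sequence of $R$-modules with $F$ flat. If $N_0\subset N$ is a finitely generated submodule, then $K\cap N_0$ is contained in a finitely generated submodule of $K$.
\end{lemma}

\begin{proof}
Choose $\phi:R^r\to N$ with image $N_0$ and let $Z=\phi^{-1}(K)$. Choose $z_1,\dots,z_p\in Z$ which span the same subspace of $D^r$ as $Z$ does. The composite $R^r\to F$ kills the $z_i$. By the equational criterion for flatness (see \cite{La}, \S4), it factors as
$$R^r\stackrel{\alpha}\to R^q\stackrel{\beta}\to F$$
with $\alpha(z_i)=0$ for all $i$. Since $\alpha$ extends to a linear map $D^r\to D^q$, we have $\alpha(Z)=0$. Lift $\beta$ to $\beta':R^q\to N$. Then $\theta=\phi-\beta'\alpha$ takes values in $K$ and agrees with $\phi$ on $Z$. Hence $K\cap N_0=\phi(Z)\subset\theta(R^r)\subset K$.
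\end{proof}

\begin{proof}[Proof of Theorem \ref{frei}]
Let $s\in H$ lie in the normal closure of $\mathcal A$. Then $s$ lies in the subgroup generated by finitely many conjugates
$$n_j=c_ja_jc_j^{-1}\qquad(c_j\in\Lambda,\ a_j\in\mathcal A,\ 1\le j\le m).$$
Let $\Pi$ be any subgroup containing all the $n_j$. We say that $j$ and $l$ are $\Pi$-equivalent if $a_j=a_l$ and $c_jc_l^{-1}\in\Pi$. In that case $n_j$ and $n_l$ are conjugate in $\Pi$. From $\delta(n_j)=(1-n_j)\delta(c_j)+c_j\delta(a_j)$ we get
$$\delta_\Pi(n_j)=1\otimes c_j\delta(a_j).$$
Call $\Pi$ admissible if it is good, it contains all the $n_j$, and the elements $\delta_\Pi(n_j)$ are linearly independent when one index $j$ is taken from each $\Pi$-equivalence class. By hypothesis (2), $\Lambda$ is admissible.

\medskip
\noindent{\it Step 1: choosing a subgroup.}
Take an admissible subgroup $\Pi^*$ with the greatest possible number $\mu\le m$ of equivalence classes. Let $\Pi_0$ be the finitely generated subgroup generated by the $n_j$ and by the elements $c_jc_l^{-1}$ with $j$ and $l$ being $\Pi^*$-equivalent.

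By Lemma \ref{good}(a) and Zorn's lemma, there is a minimal good subgroup $\Pi$ with $\Pi_0\le\Pi\le\Pi^*$. It defines the same equivalence relation as $\Pi^*$. It is admissible, since $\delta_\Pi(n_j)$ maps to $\delta_{\Pi^*}(n_j)$ under $\Q\otimes_\Pi M\to\Q\otimes_{\Pi^*}M$.

Put $R=\Q[\pi(\Pi)]$. By minimality and Lemma \ref{good}(b), a derivation from $\Pi$ to an $R$-module is zero if it vanishes on $\Pi_0$. Apply this to $g\mapsto 1\otimes(g-1)$, taken with values in the quotient of $R\otimes_\Pi I_\Pi$ by the submodule generated by the $1\otimes(g-1)$ with $g\in\Pi_0$. We see that this quotient is zero. Hence $R\otimes_\Pi I_\Pi$ is a finitely generated $R$-module.

\medskip
\noindent{\it Step 2: the map $H_1(\Pi;\Q)\to\Q\otimes_\Pi M$ induced by $\delta_\Pi$ is injective.}
As $\Pi$ is admissible, it is enough to show that the $n_j$ span $H_1(\Pi;\Q)$. If they do not, there is a non-zero homomorphism $\psi:\Pi\to\Q$ which kills them all. By Step 1, $\psi$ is non-zero on $\Pi_0$. So $\psi(c_jc_l^{-1})\ne0$ for some $\Pi$-equivalent pair $j,l$.

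The subgroup $\Pi'=\ker\psi$ is good by Lemma \ref{good}(b), it contains the $n_j$, and it has more than $\mu$ equivalence classes. We will reach a contradiction by showing that it is admissible.

Renumber so that $1,\dots,\mu$ represent the $\Pi$-equivalence classes. For $i\le\mu$, lift $c_i\delta(a_i)\in M$ to $w_i\in C$. Let
$$\partial':B\oplus(\Q\Pi)^\mu\to C$$
be the map of projective $\Q\Pi$-modules which is $\partial$ on $B$ and sends the $i$-th basis element to $w_i$. Since $\Pi$ is admissible, $\Q\otimes_\Pi\partial'$ is injective.

Let $T=\Q[\Pi/\Pi']$, with augmentation ideal $J$. Then $\bigcap_nJ^n=0$, and $\Pi$ acts trivially on each $J^n/J^{n+1}$. By Lemma \ref{filt}, $T\otimes_\Pi\partial'$ is injective. Therefore the elements
$$v_i=1\otimes c_i\delta(a_i)\in T\otimes_\Pi M=\Q\otimes_{\Pi'}M\qquad(1\le i\le\mu)$$
are linearly independent over $T$.

If $l$ is $\Pi$-equivalent to $i\le\mu$, then $\delta_{\Pi'}(n_l)=\gamma v_i$, where $\gamma\in\Pi/\Pi'$ is the image of $c_lc_i^{-1}$. Distinct $\Pi'$-equivalence classes give distinct pairs $(\gamma,i)$. So $\Pi'$ is admissible, which is the required contradiction.

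\medskip
\noindent{\it Step 3: the subgroup $S=\Pi\cap H$ has $H_1(S;\Q)=0$.}
Let $\Omega$ be a set of representatives for the $\Pi$-orbits in $\Lambda/H$, containing the point $o=H$. Write $\Pi_\omega$ for the stabilizer of $\omega\in\Omega$ in $\Pi$, so that $\Pi_o=S$. Put
$$N=\ker\Big(\bigoplus_{\omega\in\Omega}\Q\Pi\to\Q\Big),\qquad K_\omega=\Q\Pi\cdot I_{\Pi_\omega},\qquad K=\bigoplus_{\omega\in\Omega}K_\omega,$$
where the map is the sum of the augmentations. Since $\Q[\Lambda/H]=\bigoplus_\omega\Q\Pi/K_\omega$, there is an exact sequence $0\to K\to N\to M\to0$. The summand indexed by $o$ gives inclusions $K_o\subset I_\Pi\subset N$, and the map $I_\Pi\to M$ sends $g-1$ to $\delta(g)$.

Let $V$ be a right $R$-module. As $V\otimes_\Pi\partial$ is injective, we have $\mathrm{Tor}_1^{\Q\Pi}(V,M)=0$. So the sequence
\begin{equation}\label{seq}
0\to V\otimes_\Pi K\to V\otimes_\Pi N\to V\otimes_\Pi M\to0\tag{$**$}
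\end{equation}
is exact. Take $V=\Q$ and note that $K_o\cong\Q\Pi\otimes_SI_S$. It follows that
$$H_1(S;\Q)=\Q\otimes_\Pi K_o\longrightarrow\Q\otimes_\Pi I_\Pi=H_1(\Pi;\Q)$$
is injective, and that its image dies in $\Q\otimes_\Pi M$. By Step 2, $H_1(S;\Q)=0$.

\medskip
\noindent{\it Step 4: the group $\pi(S)$ is finitely generated.}
The map $R\otimes_\Pi\partial$ is an injection of projective $R$-modules, and it remains injective after tensoring with any right $R$-module. So its cokernel $R\otimes_\Pi M$ is flat. The group $\pi(\Pi)$ is locally indicable, so $R$ lies in a division ring by the Embedding Theorem.

We may therefore apply Lemma \ref{flat} to \eqref{seq} with $V=R$. For $N_0$ take the image of $R\otimes_\Pi I_\Pi$. This is finitely generated by Step 1, and it contains $R\otimes_\Pi K_o$. Hence $R\otimes_\Pi K_o$ lies in a finitely generated submodule of $R\otimes_\Pi K$. As it is a direct summand of $R\otimes_\Pi K$, it is itself finitely generated.

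Its image in $R\otimes_\Pi\Q\Pi=R$ is the left ideal generated by the elements $\pi(g)-1$ with $g\in S$. So this ideal is generated by finitely many of them, say by those with $g=g_1,\dots,g_q$. Let $E=\langle\pi(g_1),\dots,\pi(g_q)\rangle$. The ideal annihilates the trivial coset in $\Q[\pi(\Pi)/E]$, and thus $\pi(S)=E$.

\medskip
We have shown that $\pi(S)$ is a finitely generated subgroup of $L$ which does not map onto $\Z$. As $L$ is locally indicable, $\pi(S)$ is trivial. Since $s\in S$, we conclude that $\pi(s)=1$.
\end{proof}

\section{Replacing an aspherical 2-complex by a finite one}

Let $Y$ be an aspherical 2-complex with a single vertex, let $G=\pi_1(Y)$, and let $X$ be the universal cover of $Y$. For a subcomplex $K\subset Y$, write $\Gamma_K=\pi_1(K)$. Let $\widetilde K$ denote the universal cover of $K$, and let $\widehat K$ denote the preimage of $K$ in $X$. All chains and homology have rational coefficients.

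\begin{theorem}\label{fp}
Suppose that $G$ is of type $\FP_2$ over $\Q$ and that every connected subcomplex of $X$ has locally indicable fundamental group. Then $G$ is finitely presented.
\end{theorem}

\begin{proof}
The group $G$ is finitely generated, so there is a finite subgraph $A\subset Y$ such that $\Gamma_A\to G$ is onto. For any subcomplex $K\supset A$, the complex $\widehat K$ is connected and $\pi_1(\widehat K)=\ker(\Gamma_K\to G)$. Writing $A_K$ for the preimage of $A$ in $\widetilde K$, we have the relative boundary map
$$\partial_K:C_2(\widetilde K)\to C_1(\widetilde K,A_K).$$
This is a map of free $\Q\Gamma_K$-modules, with bases the 2-cells of $K$ and the edges of $K$ outside $A$. Its cokernel is $H_1(\widetilde K,A_K)$.

The ring $\Q G$ is the direct limit of the rings $\Q\Gamma_K$, over the finite subcomplexes $K\supset A$. So any finite set of equations between finite matrices over $\Q\Gamma_K$ which holds over $\Q G$ already holds over $\Q\Gamma_{K'}$, for some finite $K'\supset K$. We use this fact twice.

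As $X$ is contractible and $\widehat A$ is connected, $\partial_Y$ is onto and its kernel is
$$Z=H_2(X,\widehat A)\cong H_1(\widehat A).$$
This module is finitely generated, by type $\FP_2$ and Schanuel's lemma. It is a direct summand of $C_2(X)$, because the target of $\partial_Y$ is free. Choose a finite subcomplex $K_1\supset A$ with $Z\subset C_2(\widehat K_1)$. A projection of $C_2(X)$ onto $Z$ restricts to an idempotent endomorphism of $C_2(\widehat K_1)$ with image $Z$.

Lift the matrix of this endomorphism to a matrix $e$ over $\Q\Gamma_{K_1}$. There is a finite subcomplex $K_2\supset K_1$ such that the equations $e^2=e$ and $\partial_{K_1}\circ e=0$ hold over $\Q\Gamma_{K_2}$. Extend $e$ by zero on the 2-cells of $K_2$ outside $K_1$, and let $B_2$ be the kernel of the resulting idempotent. Then
$$C_2(\widetilde K_2)=\mathrm{im}(e)\oplus B_2,\qquad \partial_{K_2}(\mathrm{im}(e))=0,\qquad \Q G\otimes_{\Gamma_{K_2}}\mathrm{im}(e)=Z.$$

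Thus $\Q G\otimes_{\Gamma_{K_2}}B_2$ is a direct summand of a complement to $Z$ in $C_2(X)$. The map $\partial_Y$ is an isomorphism on such a complement, so it is split injective on this summand. Restricting a left inverse to $C_1(\widehat K_2,\widehat A)$ gives a finite matrix $\sigma$ with $\sigma\circ\partial_{K_2}=1-e$ over $\Q G$. Lift $\sigma$ to $\Q\Gamma_{K_2}$, and choose a finite subcomplex $K_3\supset K_2$ such that this equation holds over $\Q\Gamma_{K_3}$. Then the restriction of $\partial_{K_2}$ to $B_2$ becomes split injective over $\Q\Gamma_{K_3}$, with left inverse $(1-e)\circ\sigma$.

\medskip
Let $W$ be the union of $K_2$ and the 1-skeleton of $Y$. Then $\Gamma_W$ is the free product of $\Gamma_{K_2}$ and a free group. So $\Gamma_{K_2}\to\Gamma_{K_3}$ extends to a homomorphism $\pi:\Gamma_W\to\Gamma_{K_3}$ which commutes with the maps to $G$. We will apply Theorem \ref{frei} to
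$$\Lambda=\pi_1(\widehat W),\qquad H=\mathrm{im}\big(\pi_1(\widehat A)\to\Lambda\big),\qquad L=\pi_1(\widehat K_3),$$
and to the restriction $\pi:\Lambda\to L$. The group $L$ is locally indicable by assumption. For $\mathcal A$ we take one element of $\Lambda$ representing the attaching loop of each 2-cell of $X$ outside $\widehat W$.

We first verify hypothesis (1). The components of $A_W$ correspond to the cosets $\Lambda/H$, and $\widetilde W$ is simply connected. So the connecting homomorphism identifies $H_1(\widetilde W,A_W)$ with $M$. Put
$$B=\Q\Gamma_W\otimes_{\Gamma_{K_2}}B_2,\qquad C=C_1(\widetilde W,A_W),\qquad\partial=\partial_W|_B.$$
These modules are projective over $\Q\Gamma_W$, and hence over $\Q\Lambda$. The complexes $W$ and $K_2$ have the same 2-cells, and the boundary map kills $\mathrm{im}(e)$. So $\partial$ has the same image as $\partial_W$, and its cokernel is $M$.

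Since $\Gamma_W/\Lambda=G=\Gamma_{K_3}/L$, we have $\Q L\otimes_\Lambda\Q\Gamma_W\cong\Q\Gamma_{K_3}$. Therefore $\Q L\otimes_\Lambda\partial$ is the map $\Q\Gamma_{K_3}\otimes_{\Gamma_{K_2}}(\partial_{K_2}|_{B_2})$, followed by the inclusion of the direct summand spanned by the edges of $K_2$ outside $A$. This is split injective by the choice of $K_3$.

We next verify hypothesis (2). We have $\Q\otimes_\Lambda M=H_1(\widehat W,\widehat A)$, and $\delta_\Lambda$ sends a loop to its relative homology class. Consider the exact sequence
$$H_2(\widehat W,\widehat A)\to H_2(X,\widehat A)\to H_2(X,\widehat W)\to H_1(\widehat W,\widehat A).$$
The first map is onto, since $Z\subset C_2(\widehat K_1)$. So the last map is injective. The 2-cells of $X$ outside $\widehat W$ form a basis of $H_2(X,\widehat W)$, and their images are the elements $\delta_\Lambda(a)$. These are therefore linearly independent.

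As $X$ is simply connected, $\mathcal A$ normally generates $\Lambda$. Theorem \ref{frei} now gives $\pi(H)=1$. In other words, the natural map $\Gamma_A\to\Gamma_{K_3}$ kills the kernel of $\Gamma_A\to G$. So it induces a section $\iota:G\to\Gamma_{K_3}$ of the natural map $\rho:\Gamma_{K_3}\to G$. The kernel of $\rho$ is then normally generated by the elements $x^{-1}\iota\rho(x)$, where $x$ runs through a finite generating set of $\Gamma_{K_3}$. Since $K_3$ is finite, $G$ is finitely presented.
\end{proof}

Collapsing a maximal tree turns any aspherical 2-complex into one with a single vertex. The Asphericity Theorem and Theorem \ref{fp} therefore prove the implication (i)$\Rightarrow$(ii) of Theorem \ref{main}.

It remains to give the tower argument for (ii)$\Rightarrow$(iii). Applying the Asphericity Theorem in the universal cover shows that connected subcomplexes of aspherical 2-complexes are aspherical. Up to homotopy equivalence we may now take $Y$ to be a simplicial 2-complex, with any number of vertices. If $G$ is finitely presented, there is a finite connected simplicial complex $P$ and a simplicial map $f:P\to Y$ inducing an isomorphism on $\pi_1$.

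Consider factorizations $P\to Y'\to Y$ of $f$ in which $Y'$ is an aspherical simplicial 2-complex and $P\to Y'$ is a simplicial surjection. One is given by $Y'=f(P)$. In each of them $Y'$ has no more vertices than $P$, so we may choose one in which $Y'$ has as many vertices as possible.

Lift $P$ to the connected cover of $Y'$ corresponding to the image of $\pi_1(P)$. The image $Y''$ of the lift is aspherical, so it gives another such factorization. By maximality, the surjection $Y''\to Y'$ is bijective on vertices, and hence is an isomorphism. So the cover has a section and is trivial. Thus $\pi_1(P)\to\pi_1(Y')$ is onto. It is also injective, because $f$ induces an isomorphism on $\pi_1$. Hence $Y'$ is a finite aspherical 2-complex with fundamental group $G$, and Theorem \ref{main} follows.

\begin{thebibliography}{99}

\bibitem{Ad}
{\bf J.F. Adams}, `A new proof of a theorem of W.H. Cockcroft', {\em J. London Math. Soc.} 30 (1955) 482--488.

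\bibitem{BB}
{\bf M. Bestvina and N. Brady}, `Morse theory and finiteness properties of groups', {\em Invent. Math.} 129 (1997) 445--470.

\bibitem{EG}
{\bf S. Eilenberg and T. Ganea}, `On the Lusternik--Schnirelmann category of abstract groups', {\em Ann. of Math.} 65 (1957) 517--518.

\bibitem{Ge}
{\bf S.M. Gersten}, `Subgroups of word hyperbolic groups in dimension 2', {\em J. London Math. Soc.} 54 (1996) 261--283.

\bibitem{HM}
{\bf R.G. Hanlon and E. Mart\'{\i}nez-Pedroza}, `Lifting group actions, equivariant towers and subgroups of non-positively curved groups', {\em Algebr. Geom. Topol.} 14 (2014) 2783--2808.

\bibitem{Ho}
{\bf J. Howie}, `On pairs of 2-complexes and systems of equations over groups', {\em J. Reine Angew. Math.} 324 (1981) 165--174.

\bibitem{JL}
{\bf A. Jaikin-Zapirain and M. Linton}, `On the coherence of one-relator groups and their group algebras', {\em Ann. of Math.} 201 (2025) 909--959.

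\bibitem{JLA}
{\bf A. Jaikin-Zapirain and D. L\'opez-\'Alvarez}, `The strong Atiyah and L\"uck approximation conjectures for one-relator groups', {\em Math. Ann.} 376 (2020) 1741--1793.

\bibitem{Jo}
{\bf S. J{\o}ndrup}, `On finitely generated flat modules', {\em Math. Scand.} 26 (1970) 233--240.

\bibitem{La}
{\bf T.Y. Lam}, `Lectures on Modules and Rings', {\em Graduate Texts in Mathematics} 189, Springer (1999).

\bibitem{Le}
{\bf I.J. Leary}, `Uncountably many groups of type FP', {\em Proc. London Math. Soc.} 117 (2018) 246--276.

\bibitem{OA}
{\bf OpenAI}, `A finitely generated counterexample to the Eilenberg--Ganea conjecture', preprint (2026), github.com/openai/math.

\bibitem{St}
{\bf R. Strebel}, `A homological approach to the derived series of a group', {\em Comment. Math. Helv.} 49 (1974) 302--332.

\bibitem{Wh}
`On the Whitehead asphericity conjecture', preprint (2026), arXiv:2612.22493.

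\end{thebibliography}
\end{document}
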